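\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\err}{\operatorname{err}}
\newcommand{\soft}{\operatorname{soft}}
\newcommand{\Correct}{\mathsf{Correct}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\numberwithin{equation}{section}
\title{\textbf{Minimax-Optimal Pure Differentially Private Query Release\\ via Multiscale Input Smoothing}}
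\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine, up to a universal constant, the worst-case error of answering $k$ statistical queries about $N$ records from a universe of size $d$ under pure $\eps$-differential privacy. With failure probability $\beta$ and $m=\min\{N\eps,d,k\}$, the optimal maximum error is
\[
\Theta\!\left(\min\left\{1,\ \frac{\min\bigl\{m,\sqrt{m\log(ed/m)\log(ek/m)}\bigr\}+\log(1/\beta)}{N\eps}\right\}\right)
\]
for all $N,k\ge1$, $d\ge2$, $\eps\le1$ and $\beta\le1/4$. The lower bound holds for a workload fixed in advance. The upper bound is attained \emph{online}, against adaptively chosen queries, in total time $O(dk\log(2+m))$.

This improves the offline bound $O\bigl(\sqrt{\log(2d/\beta)\log(2k)/(N\eps)}\bigr)$ of Zou~\cite{Zou26}, which followed the resolution of the Nikolov--Ullman conjecture by Fitzsimons~\cite{Fit26}. We apply Zou's smoothing lemma to a sequence of increasingly sparse perturbations of the histogram. Each level of the sequence repairs the answers of the level before it, using a threshold test whose log-curvature does not grow with the number of queries.
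\end{abstract}

\section{Introduction}

A \emph{statistical query}~\cite{Kea98} asks for the average of a bounded function over the records of a database. Marginals, range counts and empirical losses all have this form. We take the records from a public universe $[d]$ and describe a database of size $N$ by its histogram $h\in\cH_{N,d}=\{h\in\mathbb Z_{\ge0}^d:\norm h_1=N\}$. A query is a vector $q\in[0,1]^d$, and its answer is $\ip qh/N$.

Accurate answers to sufficiently many queries allow the database to be reconstructed~\cite{DN03}. Differential privacy (DP) rules this out. Call two histograms \emph{adjacent} if one is obtained from the other by replacing a single record.

\begin{definition}[Pure differential privacy~\cite{DMNS06}]
A mechanism $\mathcal M$ is $\eps$-DP if $\Pr[\mathcal M(h)\in F]\le e^\eps\Pr[\mathcal M(h')\in F]$ for all adjacent $h,h'$ and all events $F$.
\end{definition}

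We seek private answers $\widehat a_1,\dots,\widehat a_k$ to queries $q_1,\dots,q_k$ with small maximum error
\[
\err(\widehat a,h)=\max_{t\in[k]}\left|\widehat a_t-\frac{\ip{q_t}h}{N}\right|.
\]
In the \emph{offline} problem, all queries are given at the start. In the \emph{adaptive} problem, an analyst chooses $q_t$ after seeing $\widehat a_1,\dots,\widehat a_{t-1}$, and privacy must hold for the entire interaction.

For many queries, the classical pure-DP error is of order $(\log d\log k/(N\eps))^{1/3}$. It is achieved offline by the small-database mechanism~\cite{BLR13} and by MWEM~\cite{HLM12}, and adaptively by private multiplicative weights~\cite{HR10,Har11}. Packing arguments~\cite{HT10,Har11} give a lower bound with exponent $1/2$, and Nikolov and Ullman~\cite{NU21} conjectured the matching upper bound $O(\sqrt{\log d\log k/(N\eps)})$. Nikolov~\cite{Nik23} settled the companion question for root-mean-square error.

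Fitzsimons~\cite{Fit26} proved the conjecture with an inefficient mechanism. Zou~\cite{Zou26} then gave a polynomial-time mechanism whose error, with probability $1-\beta$, is
\begin{equation}\label{eq:zou}
O\!\left(\sqrt{\frac{\log(2d/\beta)\log(2k)}{N\eps}}\right).
\end{equation}
That mechanism perturbs each histogram coordinate with a very small probability, and a bound on the second derivative of the log-likelihood shows that this suffices for pure privacy.

The bound \eqref{eq:zou} is known to be tight when $\beta$ is constant and both $d$ and $k$ are polynomially larger than $N$. Outside this range it can be loose, and other standard mechanisms also leave gaps. When $d=k\le N\eps$, for example, the Laplace histogram has error $O(\sqrt{d\log d}/(N\eps))$, while packing gives $\Omega(\sqrt d/(N\eps))$. Moreover, both square-root mechanisms are offline. To our knowledge, the cube-root bound has remained the best one for many adaptive queries under pure DP. The recent adaptive mechanism of Nikolov and Tang~\cite{NT26} concerns approximate DP and is competitive up to polylogarithmic factors.

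\textbf{Our Contribution.} We close these gaps. One algorithm attains the optimal worst-case error, up to a constant, jointly in $N,d,k,\eps$ and $\beta$. It handles adaptive queries, and its running time is nearly linear in the size of the query table.

\subsection{Our Results}

Throughout the paper, logarithms are natural and
\begin{equation}\label{eq:rate}
\begin{gathered}
m=\min\{N\eps,d,k\},\qquad
\cE=\min\left\{m,\sqrt{m\log\frac{ed}m\log\frac{ek}m}\right\},\\
\alpha^*(\beta)=\min\left\{1,\frac{\cE+\log(1/\beta)}{N\eps}\right\}.
\end{gathered}
\end{equation}

\begin{theorem}[Upper bound]\label{thm:upper}
There is a universal constant $C$ for which the following holds. Given $N,k\ge1$, $d\ge2$, $\eps>0$ and $0<\beta\le1/2$, an $\eps$-DP algorithm answers $k$ adaptively chosen queries in $[0,1]^d$ so that, for every $h\in\cH_{N,d}$ and every analyst,
\[
\Pr[\err(\widehat a,h)>C\alpha^*(\beta)]\le\beta .
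\]
Its total running time is $O(dk\log(2+m))$ in the model of Remark~\ref{rem:model}.
\end{theorem}

\begin{theorem}[Lower bound]\label{thm:lower}
There is a universal constant $c>0$ for which the following holds. Given $N,k\ge1$, $d\ge2$, $0<\eps\le1$ and $0<\beta\le1/4$, there are queries $q_1,\dots,q_k\in\{0,1\}^d$ such that every offline $\eps$-DP mechanism satisfies $\Pr[\err(\widehat a,h)\ge c\alpha^*(\beta)]>\beta$ for some $h\in\cH_{N,d}$.
\end{theorem}

Thus, in the worst case over workloads, adaptivity costs only a constant factor. In the offline setting we can also output a synthetic distribution, as~\cite{Zou26} does, and can meet the bound for all $\beta$ at once (Corollary~\ref{cor:offline}). The optimal expected error is therefore $\Theta(\cE/(N\eps))$ for $\eps\le1$.

\paragraph{The three regimes.}
For constant $\beta$, the optimal error is of order
\[
\begin{cases}
\min\bigl\{1,\sqrt{\log(ed/(N\eps))\log(ek/(N\eps))/(N\eps)}\bigr\}&\text{if }m=N\eps,\\[2pt]
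\min\bigl\{d,\sqrt{d\log(ek/d)}\bigr\}/(N\eps)&\text{if }m=d,\\[2pt]
\min\bigl\{k,\sqrt{k\log(ed/k)}\bigr\}/(N\eps)&\text{if }m=k.
\end{cases}
\]
The first line sharpens both logarithms in \eqref{eq:zou}. The second has the form of Spencer's discrepancy bound~\cite{Spe85}, whose role as a lower bound for private counting was shown in~\cite{MN12}. The third is the rate that Hardt and Talwar~\cite{HT10} found for the root-mean-square error of random workloads; here it bounds the maximum error of every workload.

The confidence term is additive. For $d=k=N\eps$ and $\beta=e^{-\sqrt d}$, the bound \eqref{eq:zou} is of order $d^{-1/4}\sqrt{\log d}$, whereas ours is $O(d^{-1/2})$. In the range where \eqref{eq:zou} was already tight, our gains are adaptivity and running time. We do not claim optimality for individual workloads or for $\eps>1$, and we have not optimized constants.

\begin{table}[h]
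\centering\small
\begin{tabular}{@{}llll@{}}
\toprule
Method&Maximum error&Queries&Running time\\
\midrule
Laplace histogram~\cite{DMNS06}&$\sqrt{d\log k}/(N\eps)$&offline&$O(dk)$\\
$\ell_\infty$-norm mechanism~\cite{SU16}&$k/(N\eps)$&adaptive&$O(dk)$\\
Multiplicative weights~\cite{HR10,Har11}&$(\log d\log k/(N\eps))^{1/3}$&adaptive&polynomial\\
Transcript envelope~\cite{Fit26}&$\sqrt{\log d\log k/(N\eps)}$&offline&inefficient\\
Input smoothing~\cite{Zou26}&$\sqrt{\log d\log k/(N\eps)}$&offline&$O(dk\lceil N\eps/\log(2k)\rceil)$\\
This paper&$\cE/(N\eps)$, optimal&adaptive&$O(dk\log(2+m))$\\
\bottomrule
\end{tabular}
\caption{Pure-DP query release at constant failure probability.}
\end{table}

\section{Technical Overview}

We work with the rescaled histogram $x=\eps h/2$, and write $D=\log(ed/m)$ and $K=\log(ek/m)$. Apart from some easy cases, the goal is to estimate each $\ip{q_t}x$ within $O(\sqrt{mDK}+\log(1/\beta))$. Constants are suppressed in this section.

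\subsection{Smoothing at a Larger Density}

Zou's lemma applies to a mechanism whose log-likelihood has second derivative at least $-\omega^2$ in each input coordinate. If we add unit Laplace noise to each coordinate with probability $\pi$, the log-likelihood becomes Lipschitz with constant about $1+\omega\sqrt{\log(1/\pi)}$. In~\cite{Zou26}, $\pi\approx\beta/d$, so the perturbation $Z$ is usually zero. We take $\pi\approx m/d$, which replaces $\log(d/\beta)$ by $D$.

Two difficulties follow. First, $Z$ now has about $m$ nonzero entries, and an adaptive analyst who learns their signs can make $\ip qZ$ as large as $m$. Second, a union bound over the queries costs $\log k$, while we can afford only $K$. At that smaller cost, some answers will be outliers.

\subsection{Each Level Repairs the Previous One}

We handle both difficulties by repeating the construction at scales $m_\ell=2^{-\ell}m$. Level $\ell$ holds a hidden vector $v_\ell=x+Z_\ell$, where $Z_\ell$ has about $m_\ell$ nonzero entries. It produces answers whose error \emph{relative to $v_\ell$} is the sum of a uniformly small vector and a vector of small Euclidean norm.

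The level starts from the answers for $v_{\ell-1}$. Whenever a private test detects a large error, it makes two updates. A multiplicative-weights update learns $v_\ell-v_{\ell-1}$, and a fixed additive step moves the current answer in case it is an outlier. With $T$ updates, the uniform error grows by about
\[
\underbrace{m_\ell\sqrt{D/T}}_{\text{learning and outliers}}+\underbrace{\sqrt{TD}\,\log(ek/T)}_{\text{testing}} .
\]
For $T\approx m_\ell/K$ this is about $\sqrt{m_\ell DK}$. These increments decay geometrically, so they remain summable when the privacy budget is split among the levels.

\subsection{A Threshold Test with Bounded Curvature}

A level runs about $k$ tests but can pay for only $T$ of them. We use a sparse-vector test whose passing probabilities telescope. The likelihood of all the passes is then a power of a single sum of exponentials, and the total curvature is proportional to $T$. The same formula gives accuracy by a union bound over the possible sets of update times, which costs $\log(ek/T)$ per update.

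\subsection{The Confidence Term}

Level $\ell$ fails with probability $O(e^{-m_\ell})$. We stop when $m_\ell\approx\sqrt{mDK}+\log(1/\beta)$, at which point $\norm{Z_\ell}_1$ is within the target error. A last stage, with a one-sided test, removes the remaining outliers.

At such small failure probabilities, a single entry of $Z_\ell$ may be huge, and this would spoil the learning bound. Each level therefore also publishes a Gaussian-noised copy of $v_\ell$, from which the large entries of $v_\ell-v_{\ell-1}$ can be subtracted in advance.

\paragraph{Origins of the ingredients.}
The smoothing lemma, and the use of log-sum-exp curvature to verify its hypothesis, are from~\cite{Zou26}. Updates without numerical measurements are used in~\cite{Fit26,Zou26}. The test-and-update scheme is that of~\cite{HR10,GRU12}. Threshold tests go back to~\cite{DNRRV09}, and versions with exponential or Gumbel noise, including closed-form likelihoods, appear in~\cite{Dur23}. Correcting outliers by sparse vector to avoid a union bound was developed for approximate DP in~\cite{SU16,GZ21,GKM21}. A different layered scheme, based on subspaces, appears in~\cite{NT26}. Our learner is the signed exponentiated-gradient algorithm~\cite{KW97}, and soft thresholding is classical~\cite{DJ94}. Theorem~\ref{thm:lower} uses the packing method of~\cite{HT10,Har11,De12}, with parameters chosen to cover every regime.

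\section{Preliminaries}

\subsection{Basics of Differential Privacy}

An interactive mechanism is $\eps$-DP if, for every analyst, the map from the database to the transcript is $\eps$-DP. Accuracy is required for every database and every analyst, including an analyst who knows the database. By conditioning on the analyst's coins, we may assume in all proofs that the analyst is deterministic. We use closure of DP under post-processing, and group privacy: replacing $t$ records changes probabilities by a factor of at most $e^{\eps t}$~\cite{DR14}.

A function $p:\R^d\to[0,\infty)$ is \emph{$\gamma$-log-Lipschitz} if $p(x')\le e^{\gamma\norm{x-x'}_1}p(x)$ for all $x,x'$. These constants add under products. For adjacent histograms, the vectors $x=\eps h/2$ are within $\ell_1$-distance $\eps$. Hence a mechanism run on $x$ is $\eps$-DP if the density of each transcript is a $1$-log-Lipschitz function of $x$.

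\subsection{Probability Tools}

We write $y_+=\max\{y,0\}$. The Laplace law of scale $\sigma$ has density $e^{-|y|/\sigma}/(2\sigma)$. A standard Gaussian $g$ satisfies $\Pr[|g|>y]\le e^{-y^2/2}$ for all $y\ge0$.

\begin{lemma}\label{lem:tail}
Let $Y_1,\dots,Y_n\ge0$ be independent, with $\Pr[Y_j>y]\le\pi e^{-y}$ for all $y\ge0$. Then $\Pr[\sum_jY_j>2\pi n+2b]\le e^{-b}$ for every $b\ge0$.
\end{lemma}
\begin{proof}
We have $\E e^{Y_j/2}=1+\frac12\int_0^\infty e^{y/2}\Pr[Y_j>y]\,dy\le1+\pi\le e^\pi$. Apply Markov's inequality to $\exp(\sum_jY_j/2)$.
\end{proof}

\section{Input Smoothing for Threshold Tests}

Let $\mathrm{SL}(\pi,\sigma)$ be the law of a vector in $\R^d$ with independent coordinates, each of which is Laplace of scale $\sigma$ with probability $\pi$ and zero otherwise. The following lemma is due to Zou, who states it for probability mass functions. We need it for bounded densities, and Appendix~\ref{app:smooth} recalls the proof.

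\begin{lemma}[Sparse smoothing~\cite{Zou26}]\label{lem:smooth}
Let $0<\pi<1$ and $0<\omega\le1/\sigma$. Let $p:\R^d\to(0,\infty)$ be bounded and twice continuously differentiable, with $\partial_j^2\log p\ge-\omega^2$ everywhere for all $j$. If $Z\sim\mathrm{SL}(\pi,\sigma)$, then $x\mapsto\E\,p(x+Z)$ is log-Lipschitz with constant $1/\sigma+\omega\sqrt{2\log(4/\pi)}$.
\end{lemma}

A \emph{test} has parameters $T\in\mathbb Z_{\ge1}$, $\lambda>0$ and $\tau\in\R$. It receives scores $X_1,X_2,\dots$ one at a time, and either \emph{passes} or \emph{fires} on each. After firing $T$ times it is \emph{retired} and receives no more scores. Put $w_i=e^{\lambda(X_i-\tau)}$. We use two tests.
\begin{itemize}
\item The \textbf{soft test} passes $X_i$ with probability
\[
\left(\frac{T+W_i}{T+W_i+w_i}\right)^T,
\]
where $W_i$ is the sum of $w_j$ over the previously passed scores.
\item The \textbf{hard test} first draws a hidden exponential variable $\rho$ of mean $8$. It then fires on $X_i$ with probability $\min\{1,w_ie^{-\lambda\rho}\}$. In particular, every score that it passes is less than $\tau+\rho$.
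\end{itemize}

Fix a finite sequence of scores and a set $F$ of firing positions, with $|F|\le T$. Let $p$ be the probability of this sequence of outcomes, and let $W=\sum_{i\notin F}w_i$. For the soft test the passing probabilities telescope, so
\begin{equation}\label{eq:soft}
p=\left(1+\frac WT\right)^{-T}\prod_{i\in F}\psi\bigl(\log w_i-\log(T+W_i)\bigr),\qquad \psi(y)=1-(1+e^y)^{-T}.
\end{equation}
Since $\psi(y)\le Te^y$, the soft test fires with probability at most $w_i$. So does the hard test, for every value of $\rho$. Consequently,
\begin{equation}\label{eq:pattern}
p\le\prod_{i\in F}w_i\quad\text{for both tests},\qquad p\le(1+W/T)^{-T}\quad\text{for the soft test}.
\end{equation}

\begin{lemma}[Likelihood of a test]\label{lem:tests}
Suppose that $X_i=\ip{g_i}v+b_i$, with fixed $g_i\in[-1,1]^d$ and $b_i\in\R$. Fix $F$ and regard $p$ as a function of $v$.
\begin{enumerate}[label=(\roman*)]
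\item For the soft test, $p$ is positive and smooth, and $\partial_j^2\log p\ge-18T\lambda^2$ for all $j$.
\item For the hard test, $p$ (averaged over $\rho$) is $(1/8+2\lambda T)$-log-Lipschitz.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Positivity and smoothness are clear from \eqref{eq:soft}. We first bound the derivatives of $\phi=\log\psi$. With $u=e^y/(1+e^y)$,
\[
\psi=1-(1-u)^T,\qquad\psi'=Tu(1-u)^T,\qquad\psi''=\psi'\cdot(1-(T+1)u).
\]
Since $(1-u)^{-T}-1\ge e^{Tu}-1\ge Tu+(Tu)^2/2$, we obtain $0\le\phi'\le1/(1+Tu/2)$. Therefore
\[
\phi''=\phi'(1-\phi')-(T+1)u\,\phi'\ge-2Tu\,\phi'\ge-4 .
\]
Let $U$ be either $\log(T+W)$ or $\log(T+W_i)$. As a function of $v_j$, it is the logarithm of a sum of exponentials of affine functions with slopes in $[-\lambda,\lambda]$. Its first two derivatives are the mean and the variance of these slopes under a probability distribution. Hence $|\partial_jU|\le\lambda$ and $0\le\partial_j^2U\le\lambda^2$.

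The first factor of \eqref{eq:soft} thus contributes at least $-T\lambda^2$ to $\partial_j^2\log p$. The function $y_i=\log w_i-\log(T+W_i)$ satisfies $|\partial_jy_i|\le2\lambda$ and $\partial_j^2y_i\ge-\lambda^2$, so
\[
\partial_j^2\,\phi(y_i)=\phi''(y_i)(\partial_jy_i)^2+\phi'(y_i)\,\partial_j^2y_i\ge-17\lambda^2 .
\]
There are at most $T$ such terms.

(ii) Let $\delta=\norm{v-v'}_1$. Replacing $(v,\rho)$ by $(v',\rho+\delta)$ decreases each $X_i-\rho$ by an amount in $[0,2\delta]$. No passing probability decreases, and each firing probability is multiplied by at least $e^{-2\lambda\delta}$. The density of $\rho$ is multiplied by $e^{-\delta/8}$. Integrating over $\rho\ge0$ gives $p(v')\ge e^{-(1/8+2\lambda T)\delta}p(v)$.
\end{proof}

\section{An Online Correction Process}

The process in this section turns answers for one vector into answers for a nearby vector. We measure the quality of the answers, and the difference between the vectors, as follows.

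\begin{definition}
Answers $a_1,\dots,a_k$ to $q_1,\dots,q_k$ are \emph{$(r,S)$-accurate for $v$} if
\[
\sum_{t=1}^k\bigl(|\ip{q_t}v-a_t|-r\bigr)_+^2\le S^2 .
\]
A vector $z\in\R^d$ is \emph{$(R,D)$-spread} if $\norm z_1\le R$ and $d\norm z_2^2\le e^{2D-2}R^2$.
\end{definition}

Given $R\ge0$, $D\ge1$ and $T$, put $\eta=2\sqrt{D/T}$. For $G\in\R^d$, define $\widehat z(G)\in\R^d$ by
\[
\widehat z(G)_j=\frac{R\sinh(\eta G_j)}{\sum_{i=1}^d\cosh(\eta G_i)} .
\]
Algorithm~\ref{alg:correct} can be run with either test. It uses the private vector $v$ only to compute the scores.

\begin{algorithm}[ht]
\caption{$\Correct(v,\mu;\,r,S,R,D,T,\lambda)$}\label{alg:correct}
\begin{algorithmic}[1]
\Require private $v\in\R^d$; public $\mu\in\R^d$, $r,R\ge0$, $S,\lambda>0$, $D\ge1$, and an integer $1\le T\le k$.
\State Set $\Delta=S/\sqrt T$, $\ \Gamma=\log(4ek/T)$, $\ \tau=r+\Delta+3R\sqrt{D/T}+2\Gamma/\lambda$.
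\State Start a test with parameters $(T,\lambda,\tau)$, and set $G\gets0$.
\For{$t=1,\dots,k$}
\State Receive a query $q_t$ and an incoming answer $a_t$. Set $o\gets0$.
\Loop
\State $a'_t\gets a_t+\ip{q_t}{\mu+\widehat z(G)}+o$ and $X\gets\ip{q_t}v-a'_t$.
\State If the test is retired, leave the loop.
\State Submit $X$ to the test. If it passes, submit $-X$. If both pass, leave the loop.
\State Let $s\in\{\pm1\}$ record the score that fired: $s=1$ for $X$ and $s=-1$ for $-X$.
\State $G\gets G+sq_t$ and $o\gets o+s\Delta$.
\EndLoop
\State Output $a'_t$.
\EndFor
\end{algorithmic}
\end{algorithm}

Each iteration of the inner loop ends with a firing or an output. There are therefore at most $k+T\le2k$ iterations and at most $4k$ submitted scores.

\subsection{Progress of the Updates}

\begin{lemma}[Regret against a spread vector]\label{lem:regret}
Let $g_1,\dots,g_T\in[-1,1]^d$ and $G^{(i)}=g_1+\dots+g_i$. If $z$ is $(R,D)$-spread, then
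\[
\sum_{i=1}^T\ip{g_i}{z-\widehat z(G^{(i-1)})}\le3R\sqrt{DT}.
\]
\end{lemma}
\begin{proof}
The case $R=0$ is trivial, so let $R>0$. Put $\Psi(G)=\frac1d\sum_j\cosh(\eta G_j)\ge1$. Draw $(j,s)\in[d]\times\{\pm1\}$ with probability proportional to $e^{s\eta G_j}$. For $g\in[-1,1]^d$, the variable $sg(j)$ lies in $[-1,1]$ and has mean $\ip g{\widehat z(G)}/R$. By Hoeffding's lemma,
\[
\frac{\Psi(G+g)}{\Psi(G)}=\E e^{\eta sg(j)}\le\exp\left(\frac\eta R\ip g{\widehat z(G)}+\frac{\eta^2}2\right).
\]
From now on write $G=G^{(T)}$. Multiplying these bounds gives
\begin{equation}\label{eq:potential}
R\log\Psi(G)\le\eta\sum_i\ip{g_i}{\widehat z(G^{(i-1)})}+R\eta^2T/2 .
\end{equation}
For $a\ge0$, $c>0$ and $y\in\R$ we have $ay\le a\log(1+a/c)+ce^y$, as one sees by maximizing $ay-ce^y$ over $y$. Apply this with $a=|z_j|$, $c=R/d$ and $y=\eta|G_j|-\log\Psi(G)$, and sum over $j$. Since $\sum_je^{\eta|G_j|}\le2d\,\Psi(G)$,
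\[
\eta\ip Gz\le R\log\Psi(G)+\sum_j|z_j|\log\left(1+\frac{d|z_j|}R\right)+2R .
\]
The weights $|z_j|/R$ sum to at most one. By concavity of the logarithm, the middle sum is at most $R\log(1+d\norm z_2^2/R^2)\le2RD$. Combining this with \eqref{eq:potential} and $D\ge1$ bounds the regret by $4RD/\eta+R\eta T/2=3R\sqrt{DT}$.
\end{proof}

\begin{lemma}[Deterministic progress]\label{lem:progress}
Consider a run of Algorithm~\ref{alg:correct} in which the test fires $T$ times. Suppose that the incoming answers are $(r,S)$-accurate for a vector $v'$, and that $z=v-v'-\mu$ is $(R,D)$-spread. Then the scores that fired sum to at most $T(\tau-2\Gamma/\lambda)$.
\end{lemma}
\begin{proof}
Let $e_t=\ip{q_t}{v'}-a_t$ and $\xi_t=(|e_t|-r)_+$. A score that fires with sign $s$ on query $t$ equals
\[
\ip{sq_t}{z-\widehat z(G)}+s(e_t-o),
\]
where $G$ and $o$ have their values before the update. By Lemma~\ref{lem:regret}, the first terms sum to at most $3R\sqrt{DT}$.

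Suppose that query $t$ causes $J_t$ firings, whose signs sum to $\nu_t$. Telescoping the identity $(o+s\Delta)^2-o^2=2\Delta so+\Delta^2$ over these firings gives $\sum so=\Delta(\nu_t^2-J_t)/2$. Since $|\nu_t|\le J_t$,
\[
\sum s(e_t-o)\le rJ_t+|\nu_t|\xi_t-\frac{\Delta\nu_t^2}2+\frac{\Delta J_t}2\le\left(r+\frac\Delta2\right)J_t+\frac{\xi_t^2}{2\Delta}.
\]
Sum over $t$, using $\sum_tJ_t=T$ and $\sum_t\xi_t^2\le S^2=T\Delta^2$. The second terms total at most $T(r+\Delta)$, which proves the claim.
\end{proof}

\subsection{Accuracy of One Correction}

\begin{proposition}\label{prop:correct}
Fix $v,v',\mu$ such that $v-v'-\mu$ is $(R,D)$-spread. For the hard test, also fix $\rho$. Suppose that each pair $(q_t,a_t)$ is a deterministic function of $a'_1,\dots,a'_{t-1}$. With probability at least $1-e^{-\Gamma T}$, the following implication holds. If the incoming answers are $(r,S)$-accurate for $v'$, then
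\begin{enumerate}[label=(\roman*)]
\item with the soft test, the outputs are $(\tau+2\Gamma/\lambda,\sqrt T/\lambda)$-accurate for $v$;
\item with the hard test, $\max_t|\ip{q_t}v-a'_t|\le\tau+\rho$.
\end{enumerate}
\end{proposition}
\begin{proof}
A complete run, including its queries and incoming answers, is determined by its set $F\subseteq[4k]$ of firing positions. So there are at most $\sum_{j\le T}\binom{4k}j\le(4ek/T)^T=e^{\Gamma T}$ runs. The probability of a run is the quantity $p$ in \eqref{eq:pattern}, evaluated at the scores of that run.

Call a run \emph{bad} if its incoming answers are $(r,S)$-accurate for $v'$ and one of the following holds: $|F|=T$, or the test is soft and $W>Te^{2\Gamma}$. In the first case, Lemma~\ref{lem:progress} gives $\prod_{i\in F}w_i\le e^{-2\Gamma T}$. In the second, $(1+W/T)^{-T}\le e^{-2\Gamma T}$. By \eqref{eq:pattern}, the bad runs have total probability at most $e^{-\Gamma T}$.

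Now take a run that is not bad and has accurate incoming answers. Its test is never retired, so both $e'_t=\ip{q_t}v-a'_t$ and $-e'_t$ were passed for every output $a'_t$. This proves (ii). For the soft test it gives $\sum_te^{\lambda(|e'_t|-\tau)}\le W\le Te^{2\Gamma}$. Since $y_+^2\le e^y$ for all real $y$,
\[
\lambda^2\sum_t\bigl(|e'_t|-\tau-2\Gamma/\lambda\bigr)_+^2\le\sum_te^{\lambda(|e'_t|-\tau)-2\Gamma}\le T,
\]
which is (i).
\end{proof}

\section{The Private Query-Release Algorithm}

Set
\[
B=\sqrt{m\log(ed/m)\log(ek/m)}+\log(8/\beta)>1 .
\]
When $m<2B$, standard mechanisms already suffice, as we show in Section~\ref{sec:main}. Until then we assume $m\ge2B$. Let $L=\lfloor\log_2(m/B)\rfloor\ge1$, and for $0\le\ell\le L$ define
\begin{align*}
m_\ell&=2^{-\ell}m,&D_\ell&=\log(ed/m_\ell),&K_\ell&=\log(ek/m_\ell),\\
\pi_\ell&=m_\ell/(ed)=e^{-D_\ell},&T_\ell&=\lceil m_\ell/K_\ell\rceil,&\Gamma_\ell&=\log(4ek/T_\ell).
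\end{align*}
Note that $B\le m_L<2B$ and $D_\ell,K_\ell\ge1$. Let $\bar\sigma_\ell=8(\ell+1)^2$. The Laplace scales are $\sigma_\ell=\bar\sigma_\ell$ for $\ell<L$, and $\sigma_L=8$. The remaining parameters are
\[
\lambda_\ell=\frac1{12\sigma_\ell\sqrt{T_\ell D_\ell}},\qquad
S_\ell=36\sigma_\ell m_\ell\sqrt{D_\ell},\qquad
R_\ell=70\bar\sigma_\ell m_\ell,\qquad
\theta_\ell=8\bar\sigma_\ell D_\ell,
\]
together with $r_0=0$ and
\begin{equation}\label{eq:r}
r_\ell=r_{\ell-1}+\frac{S_{\ell-1}}{\sqrt{T_\ell}}+3R_\ell\sqrt{\frac{D_\ell}{T_\ell}}+\frac{4\Gamma_\ell}{\lambda_\ell}\qquad(1\le\ell\le L).
\end{equation}
We write $\soft_\theta(y)=\operatorname{sign}(y)(|y|-\theta)_+$, applied coordinatewise to vectors. All random draws in Algorithm~\ref{alg:main} are independent, and each test has its own coins.

\begin{algorithm}[ht]
\caption{Adaptive query release by multiscale input smoothing}\label{alg:main}
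\begin{algorithmic}[1]
\Require $h\in\cH_{N,d}$; public $k,\eps,\beta$ with $m\ge2B$.
\State Set $x=\eps h/2$.
\For{$\ell=0,\dots,L$}
\State Draw $Z_\ell\sim\mathrm{SL}(\pi_\ell,\sigma_\ell)$. Set $v_\ell=x+Z_\ell$ and $y_\ell=v_\ell+\mathcal N(0,16\sigma_\ell^2D_\ell I_d)$.
\EndFor
\State If $m\ne k$, reset $v_0=y_0=0$.
\For{$\ell=1,\dots,L$}
\State Set $\mu_\ell=\soft_{\theta_\ell}(y_\ell-y_{\ell-1})$.
\State Start level $\ell$ as $\Correct(v_\ell,\mu_\ell;\,r_{\ell-1},S_{\ell-1},R_\ell,D_\ell,T_\ell,\lambda_\ell)$ with the soft test.
\EndFor
\State Start the last stage as $\Correct(x,0;\,r_L+24m_L,S_L,0,1,T_L,1/(16T_L))$ with the hard test.
\For{each arriving query $q_t$}
\State Level $0$: set $a_t^{(0)}=\ip{q_t}{v_0}+\mathcal N(0,9\sigma_0^2kD_0)$ if $m=k$, and $a_t^{(0)}=0$ otherwise.
\State For $\ell=1,\dots,L$, give $(q_t,a_t^{(\ell-1)})$ to level $\ell$ and call its output $a_t^{(\ell)}$.
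\State Give $(q_t,a_t^{(L)})$ to the last stage and call its output $a_t^*$.
\State Release $\widehat a_t=2a_t^*/(N\eps)$, clipped to $[0,1]$.
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{lemma}[Parameters]\label{lem:param}
For $0\le\ell\le L$ we have $1\le T_\ell\le k$ and
\[
\frac{m_\ell}{K_\ell}\le T_\ell\le\frac{3m_\ell}{K_\ell},\qquad K_\ell\le\Gamma_\ell\le3K_\ell .
\]
In particular, $m_\ell\le T_\ell\Gamma_\ell\le9m_\ell$ and $\sqrt{T_\ell}/\lambda_\ell\le S_\ell$.
\end{lemma}
\begin{proof}
Since $mD_0K_0\le B^2$ and $B\le m$, we have $K_0\le B$. Also $K_\ell-K_0=\log(m/m_\ell)\le\log m\le\sqrt m\le B$. Hence $K_\ell\le2m_\ell$, and $T_\ell\le m_\ell/K_\ell+1\le3m_\ell/K_\ell$.

Next, $T_\ell\le\lceil m_\ell\rceil\le\min\{k,2m_\ell\}$, which gives $\Gamma_\ell\ge K_\ell$. From $T_\ell\ge m_\ell/K_\ell$ we get $\Gamma_\ell\le K_\ell+\log(4K_\ell)\le3K_\ell$. Finally, $\sqrt{T_\ell}/\lambda_\ell=12\sigma_\ell T_\ell\sqrt{D_\ell}$ and $T_\ell\le3m_\ell$.
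\end{proof}

\subsection{Privacy Analysis}

\begin{proposition}\label{prop:privacy}
Algorithm~\ref{alg:main} is $\eps$-DP against adaptive analysts.
\end{proposition}
\begin{proof}
Fix a deterministic analyst. The \emph{extended transcript} consists of the vectors $y_\ell$, the answers $a_t^{(0)}$, and all test outcomes. If $m\ne k$, level $0$ is constant and we omit it.

Replaying the algorithm shows that the extended transcript determines every query, every $\mu_\ell$, every state $(G,o)$ and every candidate answer, without reference to $x$. In particular it determines the analyst's view. Once it is fixed, each score at level $\ell$ has the form $\pm\ip{q_t}{v_\ell}+b$ with $q_t$ and $b$ fixed. The same holds in the last stage, with $x$ in place of $v_\ell$.

Condition on the $Z_\ell$ and $\rho$, write the density of the extended transcript by the chain rule, and group the factors by level. Since these hidden variables are independent, averaging over them gives the density
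\begin{equation}\label{eq:factor}
p_*(x)\prod_\ell\E\,p_\ell(x+Z_\ell).
\end{equation}
Here $p_*$ is the likelihood of the hard test. For $\ell\ge1$, the function $p_\ell$ is the Gaussian density of $y_\ell$ times the likelihood of the soft test at level $\ell$. The function $p_0$ is the product of the Gaussian densities of $y_0$ and of the $a_t^{(0)}$. Each $p_\ell$ is positive, smooth and bounded.

The density of $y_\ell$ contributes $-1/(16\sigma_\ell^2D_\ell)$ to $\partial_j^2\log p_\ell$. By Lemma~\ref{lem:tests}(i), the soft test contributes at least $-18T_\ell\lambda_\ell^2=-1/(8\sigma_\ell^2D_\ell)$. At level $0$, the answers contribute $-\sum_tq_t(j)^2/(9\sigma_0^2kD_0)\ge-1/(9\sigma_0^2D_0)$. In all cases,
\[
\partial_j^2\log p_\ell\ge-\frac1{5\sigma_\ell^2D_\ell}.
\]
Since $2\log(4/\pi_\ell)=2(D_\ell+\log4)\le5D_\ell$, Lemma~\ref{lem:smooth} shows that the $\ell$th factor in \eqref{eq:factor} is $(2/\sigma_\ell)$-log-Lipschitz. By Lemma~\ref{lem:tests}(ii), $p_*$ is $(1/4)$-log-Lipschitz. The product is therefore log-Lipschitz with constant at most
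\[
\sum_{\ell<L}\frac1{4(\ell+1)^2}+\frac14+\frac14\le1 .\qedhere
\]
\end{proof}

\subsection{Accuracy Analysis}

Let $\mathcal A_\ell$ be the event $\norm{Z_\ell}_1\le3\sigma_\ell m_\ell$. Lemma~\ref{lem:tail}, applied to the variables $|Z_\ell(j)|/\sigma_\ell$ with $b=m_\ell$, shows that $\mathcal A_\ell$ fails with probability at most $e^{-m_\ell}$. We next check that each level has a spread vector to learn.

\begin{lemma}\label{lem:spread}
For each $1\le\ell\le L$ there is an event $\mathcal B_\ell$, depending only on the Gaussian noise in $y_\ell$ and $y_{\ell-1}$, which fails with probability at most $e^{-m_\ell}$. On $\mathcal A_{\ell-1}\cap\mathcal A_\ell\cap\mathcal B_\ell$, the vector $z=v_\ell-v_{\ell-1}-\mu_\ell$ is $(R_\ell,D_\ell)$-spread.
\end{lemma}
\begin{proof}
We drop the subscript $\ell$ from $\bar\sigma,D,\theta$ and $R$. Write $u=v_\ell-v_{\ell-1}$ and $y_\ell-y_{\ell-1}=u+g$. The coordinates of $g$ are independent centered Gaussians of variance at most $32\bar\sigma^2D$. Set
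\[
\zeta_j=\min\{|u_j|,2\theta\},\qquad\xi_j=(|g_j|-\theta)_+ .
\]
If $|g_j|\le\theta$, then $\soft_\theta(u_j+g_j)$ lies between $0$ and $u_j$, and is within $2\theta$ of $u_j$. Since $\soft_\theta$ is $1$-Lipschitz, clipping $g_j$ to $[-\theta,\theta]$ shows that in general
\begin{equation}\label{eq:zj}
|z_j|\le\zeta_j+\xi_j .
\end{equation}

To bound $\xi$, let $\varphi(y)=y/(4\bar\sigma)+y^2/(64\bar\sigma^2D)$. For $y\ge0$,
\[
\Pr[\xi_j>y]\le\exp\left(-\frac{(\theta+y)^2}{64\bar\sigma^2D}\right)=\pi_\ell\,e^{-\varphi(y)} .
\]
Define $\mathcal B_\ell$ to be the event $\sum_j\varphi(\xi_j)\le3m_\ell$. By Lemma~\ref{lem:tail} it fails with probability at most $e^{-m_\ell}$. On $\mathcal B_\ell$,
\[
\norm\xi_1\le12\bar\sigma m_\ell,\qquad\norm\xi_2^2\le192\bar\sigma^2Dm_\ell .
\]

To bound $\zeta$, we consider three cases.
\begin{itemize}
\item If $\ell\ge2$ or $m=k$, then $u=Z_\ell-Z_{\ell-1}$ and $\norm u_1\le9\bar\sigma m_\ell$.
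\item If $\ell=1$ and $m=N\eps\ne k$, then $u=x+Z_1$ and $\norm x_1=m_1$, so $\norm u_1\le4\bar\sigma m_1$.
\item Otherwise $\ell=1$ and $m=d$. Then $D=\log(2e)$ and $\norm\zeta_1\le2\theta d=32\log(2e)\,\bar\sigma m_1$.
\end{itemize}
In every case $\norm\zeta_1\le55\bar\sigma m_\ell$, and hence $\norm\zeta_2^2\le2\theta\norm\zeta_1\le880\bar\sigma^2Dm_\ell$. Now \eqref{eq:zj} gives
\[
\norm z_1\le67\bar\sigma m_\ell\le R,\qquad\norm z_2^2\le2144\bar\sigma^2Dm_\ell\le R^2D/m_\ell .
\]
Since $d/m_\ell=e^{D-1}$ and $D\le e^{D-1}$, the vector $z$ is $(R,D)$-spread.
\end{proof}

\begin{proposition}\label{prop:accuracy}
For every $h$ and every analyst, with probability at least $1-\beta$, Algorithm~\ref{alg:main} satisfies $\max_t|\ip{q_t}x-a_t^*|=O(B)$. The implied constant is universal.
\end{proposition}
\begin{proof}
Let $\mathcal C_\ell$ be the event that the answers $a^{(\ell)}$ are $(r_\ell,S_\ell)$-accurate for $v_\ell$.

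\emph{Level $0$.} If $m\ne k$, the answers are exact for $v_0=0$. If $m=k$, their errors are $k$ independent Gaussians of variance $9\sigma_0^2kD_0$, whatever the queries are. Apply Lemma~\ref{lem:tail}, with $\pi=1$ and $b=k$, to half the squares of the standardized errors. With probability at least $1-e^{-m_0}$, the squared errors sum to at most $72\sigma_0^2k^2D_0\le S_0^2$. So $\mathcal C_0$ fails with probability at most $e^{-m_0}$.

\emph{Level $\ell\ge1$.} Condition on all randomness except the coins of the test at level $\ell$. This fixes $v_\ell$, $v_{\ell-1}$ and $\mu_\ell$, and determines whether $\mathcal A_{\ell-1}\cap\mathcal A_\ell\cap\mathcal B_\ell$ holds. It also makes each pair $(q_t,a_t^{(\ell-1)})$ a deterministic function of the earlier outputs of level $\ell$.

Apply Proposition~\ref{prop:correct}(i) with $v'=v_{\ell-1}$, using Lemma~\ref{lem:spread} for its hypothesis. At this level, $\tau+2\Gamma/\lambda=r_\ell$ by \eqref{eq:r}. Moreover, $\sqrt{T_\ell}/\lambda_\ell\le S_\ell$ and $\Gamma_\ell T_\ell\ge m_\ell$ by Lemma~\ref{lem:param}. Thus
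\[
\Pr\bigl[\mathcal A_{\ell-1}\cap\mathcal A_\ell\cap\mathcal B_\ell\cap\mathcal C_{\ell-1}\cap\mathcal C_\ell^{\,c}\bigr]\le e^{-m_\ell}.
\]

\emph{Last stage.} On $\mathcal A_L$ we have $|\ip{q_t}{v_L-x}|\le24m_L$ for all $t$. So on $\mathcal A_L\cap\mathcal C_L$, the answers $a^{(L)}$ are $(r_L+24m_L,S_L)$-accurate for $x$. Condition on everything except the firing coins of the hard test, and apply Proposition~\ref{prop:correct}(ii) with $v=v'=x$. Also, $\Pr[\rho>8m_L]=e^{-m_L}$. Outside two further events of probability at most $e^{-m_L}$ each, we obtain
\begin{equation}\label{eq:final}
\max_t|\ip{q_t}x-a_t^*|\le r_L+24m_L+\frac{S_L}{\sqrt{T_L}}+32T_L\Gamma_L+8m_L .
\end{equation}
The total failure probability is at most
\[
3\sum_{\ell=0}^Le^{-m_\ell}+2e^{-m_L}\le3\sum_{i\ge0}e^{-2^iB}+2e^{-B}\le8e^{-B}\le\beta .
\]

\emph{Summing the errors.} Let $E_\ell=\sqrt{m_\ell D_\ell K_\ell}$. Since $D_\ell\le(\ell+1)D_0$ and $K_\ell\le(\ell+1)K_0$, we have $E_\ell\le(\ell+1)2^{-\ell/2}B$. By Lemma~\ref{lem:param}, the three increments in \eqref{eq:r} are at most $72\bar\sigma_\ell E_\ell$, $210\bar\sigma_\ell E_\ell$ and $250\bar\sigma_\ell E_\ell$, respectively. Hence
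\[
r_L\le532\sum_{\ell\ge1}8(\ell+1)^32^{-\ell/2}B=O(B).
\]
Finally, $S_L/\sqrt{T_L}\le288E_L=O(B)$, $T_L\Gamma_L\le9m_L$ and $m_L<2B$. So the right side of \eqref{eq:final} is $O(B)$.
\end{proof}

\subsection{Proof of the Main Theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
In all cases we estimate $\ip{q_t}x$, multiply by $2/(N\eps)$, and clip to $[0,1]$. It suffices to show that the estimates have error $O(\cE+\log(1/\beta))$ with probability $1-\beta$. Note that $\log(8/\beta)\le4\log(1/\beta)$.

\emph{Case 1: $m\ge2B$.} Here $\cE$ equals the square root in \eqref{eq:rate}, so $B\le4(\cE+\log(1/\beta))$. Propositions~\ref{prop:privacy} and~\ref{prop:accuracy} give privacy and accuracy. Each instance of $\Correct$ runs at most $2k$ iterations of cost $O(d)$. There are $L+1\le1+\log_2m$ instances, and the rest of the algorithm costs $O(dk+dL)$.

\emph{Case 2: $m<2B$.} Whichever term attains the minimum defining $\cE$, we have $m\le8(\cE+\log(1/\beta))$. So error $O(m+\log(1/\beta))$ is enough. One of the following mechanisms achieves it in time $O(dk)$.
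\begin{itemize}
\item If $m=N\eps$, answer $0$. The error is at most $\norm x_1=m/2$.
\item If $m=d$, add independent Laplace noise of scale $1$ to the coordinates of $x$, and answer all queries from the result. Its density is $1$-log-Lipschitz in $x$. The error is at most the $\ell_1$-norm of the noise, which by Lemma~\ref{lem:tail} is at most $2d+2\log(1/\beta)$ with probability $1-\beta$.
\item If $m=k$, use the $\ell_\infty$-norm mechanism~\cite{HT10,SU16}. Let $Y$ be a uniform point of $[-1,1]^k$ multiplied by a sum of $k+1$ independent unit exponentials. Its density is $e^{-\norm y_\infty}/(2^kk!)$. Answer $a_t=\ip{q_t}x+Y_t$. For a deterministic analyst, $q_t$ is a function of $a_1,\dots,a_{t-1}$, so the map $a\mapsto Y$ is a triangular shift and preserves Lebesgue measure. The transcript density is thus proportional to $\exp(-\max_t|a_t-\ip{q_t}x|)$, which is $1$-log-Lipschitz in $x$. By Lemma~\ref{lem:tail}, $\norm Y_\infty\le2(k+1)+2\log(1/\beta)$ with probability $1-\beta$.\qedhere
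\end{itemize}
\end{proof}

\begin{remark}[Computational model]\label{rem:model}
We use the real-number model of~\cite{Zou26}. Exact arithmetic, comparisons, elementary functions and uniform samples from $(0,1)$ each have unit cost. Exponential, Laplace and Gaussian variables can be generated with a constant number of these operations.
\end{remark}

For a distribution $\widehat p$ on $[d]$, let $\err(\widehat p,h)$ denote the error of the answers $\ip{q_t}{\widehat p}$.

\begin{corollary}[Offline release]\label{cor:offline}
Suppose that the queries are given in advance and $\eps\le1$.
\begin{enumerate}[label=(\roman*)]
\item Given $\beta\le1/2$, an $\eps$-DP algorithm outputs, in time polynomial in $N,d,k$, a distribution $\widehat p$ with $\err(\widehat p,h)=O(\alpha^*(\beta))$ with probability at least $1-\beta$.
\item A single $\eps$-DP algorithm, with polynomial expected running time, has this guarantee for every $\beta\le1/2$. Its expected error is $O(\cE/(N\eps))$.
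\end{enumerate}
\end{corollary}
\begin{proof}
(i) Obtain $\widehat a$ from Theorem~\ref{thm:upper}. Round $\widehat a$ and the query entries to the nearest multiples of $1/N$. By linear programming, find a distribution $\widehat p$ that minimizes the maximum deviation for the rounded data. Comparison with $h/N$ gives $\err(\widehat p,h)\le2\err(\widehat a,h)+2/N$, and $1/N=O(\alpha^*(\beta))$.

(ii) We use rejection sampling, as in private selection~\cite{LT19}. Let $\mathcal M$ be the algorithm in (i), with privacy $\eps/4$ and failure probability $1/4$. Replacing $\eps$ by $\eps/4$ increases $\cE$ by at most a factor of $3$, so its error bound is $\alpha_0=O(\alpha^*(1/4))$. Draw $\widehat p$ from $\mathcal M(h)$ and accept it with probability
\[
A_h(\widehat p)=\exp\bigl(-\tfrac{N\eps}4(\err(\widehat p,h)-\alpha_0)_+\bigr).
\]
Repeat until a sample is accepted, and release only that sample. Each trial succeeds with probability at least $3/4$.

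The output law is the law of $\mathcal M(h)$, weighted by $A_h$ and normalized. Replacing one record changes $\err$ by at most $1/N$. Hence the weighted measure and its total mass each change by a factor of at most $e^{\eps/2}$, which proves $\eps$-DP. For $b\ge0$, the error exceeds $\alpha_0+4b/(N\eps)$ with probability at most $\frac43e^{-b}$. Both claims follow, because the error never exceeds $1$ and $\cE\ge\min\{1,N\eps\}$.
\end{proof}

\section{The Matching Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Since $\alpha^*(\beta)\le\cE/(N\eps)+\min\{1,\log(1/\beta)/(N\eps)\}$, it suffices to give one workload for each of the two terms.

\emph{The confidence term.} Let every query be the indicator of element $1$. Put
\[
b_0=\log\frac{1-\beta}\beta,\qquad t=\min\{N,\lceil b_0/\eps\rceil-1\}.
\]
Since $\beta\le1/4$, we have $b_0>1\ge\eps$ and $b_0\ge\frac34\log(1/\beta)$. Hence $\eps t<b_0$ and $t\ge\min\{N,b_0/(2\eps)\}$.

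Take two databases at distance $t$, containing $0$ and $t$ copies of element $1$. If a mechanism had error less than $t/(2N)$ with probability at least $1-\beta$ on both, group privacy would give $1-\beta\le e^{\eps t}\beta$. This contradicts $\eps t<b_0$. We obtain the lower bound $\frac3{16}\min\{1,\log(1/\beta)/(N\eps)\}$. If $m<2^{18}$, this is also $\Omega(\cE/(N\eps))$, and we are done.

\emph{The packing term.} Assume $m\ge2^{18}$, and set $m'=2^{-15}m\ge8$. With $D=\log(ed/m)$ and $K=\log(ek/m)$, define
\[
b=\min\{D+7,m'\}\ge8,\qquad w=\lceil e^b\rceil,\qquad s=\lfloor m'/b\rfloor,\qquad t=\lfloor b/(8\eps)\rfloor .
\]
Then $s,t\ge1$, $\ st\le N$, and $sw\le2m'e^{D+7}=2^{-14}e^8d\le d$. We may therefore identify $[s]\times[w]$ with a subset of the universe.

A word in $[w]^s$ has at most $2^sw^{s/2}\le w^{3s/4}$ words within Hamming distance less than $s/2$. Greedy selection gives $M=\lceil e^{bs/4}\rceil\le e^{m'}$ words with pairwise distances at least $s/2$. For each such word $u$, let $h_u$ contain $t$ copies of each element $(i,u_i)$, together with $N-st$ copies of one fixed element. Any two of these databases differ by at most $st$ replacements. For $u\ne u'$, the vector $(h_u-h_{u'})/t$ has entries in $\{0,\pm1\}$ that sum to zero, and at least $s$ of them are nonzero.

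Choose the $k$ queries independently and uniformly from $\{0,1\}^d$. For one query $q$, the quantity $\ip q{h_u-h_{u'}}$ is $t/2$ times a sum of at least $s$ independent uniform signs. Divide these signs into $J=\min\{\lceil K/3\rceil,s\}$ groups, each of size at least $s/(2J)$.

By the Paley--Zygmund inequality and symmetry, a sum of $n$ signs is at least $\sqrt n/2$ with probability at least $3/32>e^{-3}$. All the groups satisfy this at once with probability at least $e^{-3J}\ge e^{-4}m/k$. In that case,
\[
\ip q{h_u-h_{u'}}\ge\frac t2\sqrt{\frac{sJ}8}\ge\frac{t\sqrt{sJ}}6 .
\]
The probability that none of the $k$ queries achieves this is at most $\exp(-e^{-4}m)<M^{-2}$. So some workload achieves it for every pair $u\ne u'$. Its $M$ answer vectors are pairwise at least $2\alpha$ apart in $\ell_\infty$, where $\alpha=t\sqrt{sJ}/(12N)$.

Suppose that an $\eps$-DP mechanism had error less than $\alpha$ with probability at least $3/4$ on every $h_u$. The corresponding $M$ sets of outputs are disjoint. Applying group privacy from any one of the databases gives
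\[
1\ge\tfrac34Me^{-\eps st}\ge\tfrac34e^{bs/8}\ge\tfrac34e>1,
\]
a contradiction. Finally, $t\ge b/(16\eps)$, $s\ge m'/(2b)$ and $b\ge\min\{D,m'\}$, so
\[
192N\eps\,\alpha\ge b\sqrt{sJ}\ge\min\left\{\frac{m'}2,\sqrt{\frac{m'bK}6}\right\}=\Omega\bigl(\min\{m,\sqrt{mDK}\}\bigr)=\Omega(\cE).\qedhere
\]
\end{proof}

\appendix
\section{Proof of the Smoothing Lemma}\label{app:smooth}

The argument below is that of~\cite{Zou26}.

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
Set $\kappa=1/\sigma$ and $u=\sqrt{2\log(4/\pi)}>1$. Fix a coordinate $j$ and condition on the other coordinates of $Z$. Let $f$ be the resulting one-variable restriction of $p$, and define
\[
g(y)=\frac\kappa2\int_\R e^{-\kappa|t|}f(y+t)\,dt,\qquad H=(1-\pi)f+\pi g .
\]
It suffices to prove $|H'|\le(\kappa+\omega u)H$. Indeed, integrating this inequality and averaging over the other coordinates of $Z$ gives the claim for a shift in coordinate $j$. A general shift is a sequence of such shifts.

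Since $f$ is bounded and continuous, we may differentiate the kernel, which gives $|g'|\le\kappa g$. Fix $y$ and write $|f'(y)|/f(y)=\kappa+\omega a$. If $a\le u$, the inequality is immediate, so suppose $a>u$. Choose the sign $s$ in whose direction $f$ increases at $y$. Taylor's theorem for $\log f$ gives
\[
f(y+st)\ge f(y)\exp\bigl((\kappa+\omega a)t-\omega^2t^2/2\bigr)\qquad(t\ge0).
\]
Substituting $z=\omega t$ and using $\kappa\ge\omega$, we obtain
\[
\frac{g(y)}{f(y)}\ge\frac\kappa{2\omega}\int_a^{a+1}e^{az-z^2/2}\,dz\ge\frac14e^{a^2/2}.
\]
Thus $\pi g(y)/f(y)\ge e^{(a^2-u^2)/2}\ge a/u$, where the last step uses $z\ge1/z$ on $[u,a]$. Therefore
\[
|H'(y)|\le\kappa H(y)+\omega af(y)\le\kappa H(y)+\omega u\,\pi g(y)\le(\kappa+\omega u)H(y).\qedhere
\]
\end{proof}
\end{document}
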